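\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\ra}{\rightarrow}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ba}{\mathbb{A}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bl}{\mathbb{L}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\e}{\epsilon}
\newcommand{\eu}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exp}{Exp}
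\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{section}

\begin{document}
\title{Moduli spaces of sheaves of dimension 1 on $\mathbb{P}^2$ up to piecewise isomorphism.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushleft}{\textbf{Abstract.}}
We classify the moduli spaces $M(d,\chi)$ of semistable sheaves of dimension 1 on $\p^2$, singular ones included, up to cutting and pasting. For $d\geq3$, the spaces $M(d,\chi)$ and $M(d,\chi')$ are piecewise isomorphic if and only if they have the same class in the Grothendieck ring of varieties, and this happens if and only if $\gcd(d,\chi)=\gcd(d,\chi')$. When $\gcd(d,\chi)=1$, $M(d,\chi)$ is piecewise isomorphic to a disjoint union of affine spaces. In general we express the stable locus through varieties of tuples of matrices up to conjugation.
\end{flushleft}

\section{Introduction.}
Semistable sheaves on $\p^2$ with Hilbert polynomial $dn+\chi$ have an irreducible projective moduli space $M(d,\chi)$ of dimension $d^2+1$, which is smooth if $\gcd(d,\chi)=1$ (Le Potier \cite{LP}). Yuan \cite{Y1} computed the classes of $M(4,1)$, $M(5,1)$ and $M(5,2)$ in the Grothendieck ring $K_0(\mathrm{Var}_{\bc})$. They are polynomials in $\bl=[\ba^1]$, and $[M(5,1)]=[M(5,2)]$. These three spaces also have affine pavings \cite{Y2}.

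For arbitrary $d$, Bousseau \cite{Bou} showed that the intersection cohomology of $M(d,\chi)$ is of Hodge--Tate type, with Betti numbers depending only on $d$ and $\gcd(d,\chi)$. Maulik and Shen \cite{MS} proved that these numbers depend only on $d$. On the other hand, for $d\geq3$ the varieties $M(d,\chi)$ and $M(d,\chi')$ are isomorphic only when $\chi\equiv\pm\chi'\pmod d$ (Woolf \cite{Woo}).

We determine how much of the geometry is independent of $\chi$. Two varieties are \emph{piecewise isomorphic}, written $X\sim Y$, if they have finite partitions into locally closed subvarieties $X_a$ and $Y_a$ with $X_a\simeq Y_a$. This implies $[X]=[Y]$, and the converse is false (Borisov \cite{Bor}). Our main result is the following.

\begin{thm}[\textbf{Theorem \ref{class}}]\label{I1}
For $d\geq3$ and arbitrary $\chi,\chi'$ the following are equivalent.
\begin{enumerate}
\item[(i)] $M(d,\chi)\sim M(d,\chi')$.
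\item[(ii)] $[M(d,\chi)]=[M(d,\chi')]$ in $K_0(\mathrm{Var}_{\bc})$.
\item[(iii)] $\gcd(d,\chi)=\gcd(d,\chi')$.
\end{enumerate}
\end{thm}

\begin{thm}[\textbf{Theorem \ref{fine}}]\label{I2}
If $\gcd(d,\chi)=1$, then $M(d,\chi)$ is piecewise isomorphic to the disjoint union of $b_{2i}(M(d,1))$ copies of $\ba^i$ for $0\leq i\leq d^2+1$.
\end{thm}

Both theorems come from a structure theorem valid in every rank. Let $N_{k,i}$ be the variety of $i$-tuples of $k\times k$ matrices with no common proper nonzero invariant subspace, up to simultaneous conjugation. Thus $N_{1,i}=\ba^i$. Write $M^s(v)$ for the moduli space of Gieseker stable sheaves of class $v$.

\begin{thm}[\textbf{Theorem \ref{plane}}]\label{I3}
Let $\beta\in K(\p^2)$ be primitive, either of positive rank or of rank $0$ and positive degree. There are unique integers $c_{j,i}$, finitely many of them nonzero for each $j$, such that
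\[[M^s(k\beta)]=\sum_{j\mid k}\sum_{i\geq0}c_{j,i}\,[N_{k/j,i}]\qquad\text{for all }k\geq1.\]
\end{thm}

\begin{rem}
No element of $K_0(\mathrm{Var}_{\bc})$ is inverted in these statements. For $\gcd(d,\chi)=2$ the class $[M(d,\chi)]$ is still a polynomial in $\bl$, given in Corollary \ref{two}. We do not prove the conjecture of \cite{Y2} that $M(d,\chi)$ has an affine paving whenever $\gcd(d,\chi)=1$: the affine spaces of Theorem \ref{I2} may have to be cut before they are placed in $M(d,\chi)$.
\end{rem}

\begin{rem}
Schofield \cite{Sch1,Sch2} showed that moduli spaces of quiver representations and of vector bundles on $\p^2$ are birational to varieties $N_{k,i}$. Theorem \ref{I3} accounts for all strata. Our path through the Bridgeland stability conditions is the one used by Bousseau \cite{Bou}. We also use local quivers \cite{LBP,AL} and Weist's localization to covering quivers \cite{Wei}. The device of giving each piece of a wall its own vertex is modelled on the perturbation of scattering diagrams in \cite{GPS}.
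\end{rem}

Section 2 introduces standard systems, which give the precise form of Theorem \ref{I3}. Section 3 shows how to replace a standard system of stable objects by the vertices of a quiver. We apply this to quivers in Section 4, and to $\p^2$ in Section 5, where Theorems \ref{I2} and \ref{I3} are proved. Section 6 contains the proof of Theorem \ref{I1}. Two technical lemmas are proved in Appendices A and B.

\section{Standard systems.}
We work over $\bc$, and treat a constructible set as a disjoint union of locally closed pieces. We write $E(X)$ for the Hodge--Deligne polynomial and put $q=E(\ba^1)$. Two facts will be used freely; both follow by Noetherian induction.
\begin{itemize}
\item A bijective morphism is a piecewise isomorphism.
\item If $X\ra B$ and $Y\ra B$ have isomorphic reduced fibers over every scheme point of $B$, then $X\sim Y$.
\end{itemize}
A moduli space of stable objects carries a $\gm$-gerbe, namely the stack of these objects. For constructible subsets $X,Y$ of such spaces we write $X\approx Y$ if there is a piecewise isomorphism which identifies the $\gm$-gerbes on the pieces. The two facts hold for $\approx$ when the given maps respect the gerbes.

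The variety $N_{k,i}$ is the moduli space of simple $k$-dimensional modules over the free algebra on $i$ generators, so it carries such a gerbe. If it is nonempty, it is irreducible and unirational of dimension $(i-1)k^2+1$.

\begin{defn}
A \emph{system} of length $h$ and level $m$ is a sequence $X=(X_1,\ldots,X_h)$ of constructible sets with $\gm$-gerbes, such that $\dim X_k\leq mk^2+1$. It is \emph{small} if all these inequalities are strict, where $\dim\emptyset=-\infty$.

For $1\leq j\leq h$ and $0\leq i\leq mj^2+1$, the \emph{cell} $C_{j,i}$ is the system whose $k$-th term is $N_{k/j,i}$ if $j\mid k$ and is empty otherwise. A finite disjoint union of cells is called \emph{cellular}. A system $X$ is \emph{standard} if
\begin{equation}\label{std}X\sqcup T\approx P\end{equation}
term by term, where $P$ and $T$ are cellular and $T$ is small.
\end{defn}
The cell $C_{j,i}$ is small exactly when $i\leq mj^2$.

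\begin{lemma}\label{formal}
(1) If $X$ and $F$ are standard, so is $X\sqcup F$.

(2) If $X\sqcup F$ and $F$ are standard and $F$ is small, then $X$ is standard.

(3) A standard system of length $\lfloor h/j\rfloor$ and level $mj^2$, placed in the degrees $j,2j,\ldots$, is a standard system of length $h$ and level $m$.

(4) In (\ref{std}), let $c_{j,i}$ be the multiplicity of $C_{j,i}$ in $P$ minus its multiplicity in $T$. Then the $c_{j,i}$ are determined by $E(X_1),\ldots,E(X_j)$.
\end{lemma}
\begin{proof}
Parts (1) and (3) are clear. For (2), let $F\sqcup T\approx P$ and $X\sqcup F\sqcup T'\approx P'$. Then $P$ is small, and $X\sqcup(P\sqcup T')\approx P'\sqcup T$. For (4), we have $E(X_k)=\sum_{j\mid k}\sum_ic_{j,i}E(N_{k/j,i})$. The part with $j=k$ is $\sum_ic_{k,i}q^i$, so the claim follows by induction on $k$.
\end{proof}

\begin{lemma}\label{cancel}
Let $X$ be an irreducible unirational variety of dimension $n$. If $X\sqcup Z\sim Y\sqcup Z$ and $\dim Z<n$, then $X\sim Y$.
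\end{lemma}
\begin{proof}
We first show that every dense open $U\subset X$ contains a constructible subset piecewise isomorphic to $Z$. By Noetherian induction it is enough to embed in $U$ a dense open subset of an irreducible $Z$. Indeed, we can then remove the closure of the image from $U$ and continue.

After shrinking $U$ there is a finite \'etale map $f:V\ra U$ with $V\subset\ba^n$ open. The variety $Z$ is birational to a hypersurface in $\ba^{\dim Z+1}$, hence to a proper closed subvariety $Z'\subset\ba^n$. Fix $p\in V$, and move $Z'$ by an affine transformation so that it contains $p$ and no other point of $f^{-1}(f(p))$. Then $Z'\cap V\ra U$ is finite, and its fiber over $f(p)$ is one reduced point. So it is a closed immersion over a neighbourhood of $f(p)$, as required.

Since $\dim Z<n$, the given piecewise isomorphism maps a dense open $U\subset X$ isomorphically onto some $U'\subset Y$. Hence $(X-U)\sqcup Z\sim(Y-U')\sqcup Z$. Writing $U\sim Z\sqcup W$ we get
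\[X\sim(X-U)\sqcup Z\sqcup W\sim(Y-U')\sqcup Z\sqcup W\sim Y.\qedhere\]
\end{proof}

\begin{prop}\label{compare}
Let $X$ and $X'$ be standard of length $h$ and level $m$, with $E(X_k)=E(X'_k)$ for all $k\leq h$. If $X_h$ is an irreducible variety of dimension $mh^2+1$, then $X_h\sim X'_h$.
\end{prop}
\begin{proof}
Let $X\sqcup T\approx P$ and $X'\sqcup T'\approx P'$. By Lemma \ref{formal}(4), $P\sqcup T'$ and $P'\sqcup T$ consist of the same cells. So $X_h\sqcup T_h\sqcup T'_h\sim X'_h\sqcup T_h\sqcup T'_h$. The variety $X_h$ is birational to a component of $P_h$, hence is unirational. Now apply Lemma \ref{cancel}.
\end{proof}

\section{Objects with prescribed stable factors.}
Let $Q$ be a finite quiver with weights $\lambda:Q_1\ra\bz$ on its arrows. Let $\Lambda$ be either the path algebra $\bc Q$ or the Beilinson algebra of $\p^2$. In the second case $Q$ is the Beilinson quiver and $\lambda=0$. We write $|v|$ for the total dimension of a dimension vector $v$, and $\eu{\,}{\,}$ for the Euler form.

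Let $\theta$ be a linear function on dimension vectors. Following King \cite{King}, a module $V$ is semistable if $\theta(V)=0$ and $\theta(U)\leq0$ for all submodules $U$. Semistable modules form an abelian category $\ma$, whose simple objects are the stable modules. We assume that
\[\Ext^i(V,V')=0\qquad\text{for }i\geq2\text{ and }V,V'\in\ma.\]
This is automatic for $\bc Q$. The moduli spaces are denoted by $M^s_\theta(v)\subset M_\theta(v)$. Each argument involves only finitely many dimension vectors, so linear functions may be taken to be rational.

Let $\eta$ be a second linear function. We call $V\in\ma$ \emph{$\eta$-stable} if $\eta(V)=0$ and $\eta(U)<0$ for all subobjects $0\neq U\subsetneq V$ in $\ma$. This is stability for $\theta+\e\eta$ with small $\e>0$. For $\eta=0$ it is stability for $\theta$.

The group $\gm$ acts on $M_\theta(v)$, with $t$ multiplying the arrow $a$ by $t^{\lambda(a)}$. The \emph{limit} of $V\in\ma$ is the polystable module $\lim_{t\ra0}t\cdot[V]$, if it exists. For $\lambda=0$ it is the sum of the stable factors of $V$.

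The stable summands of a limit are fixed by $\gm$. A fixed stable module has a $\bz$-grading in which $a$ has degree $\lambda(a)$. This grading is unique up to shift, and we normalize it to have lowest degree $0$. Graded modules are modules over the covering quiver $Q_\lambda$, which has vertex set $Q_0\times\bz$ and arrows $(x,p)\ra(y,p+\lambda(a))$ for $a:x\ra y$. A graded module is stable over $Q_\lambda$ if and only if its underlying module is stable (see \cite{Wei}). So we identify the fixed stable modules, up to $\approx$, with the moduli spaces $M^s_\theta(\gamma)$ of $Q_\lambda$ for normalized dimension vectors $\gamma$. We write $\bar\gamma$ for the underlying dimension vector of $Q$.

For such modules $X$ and $Y$, the group $\Ext^1(X,Y)$ is graded by the weights of $\gm$, and
\begin{equation}\label{ext}
\dim\Ext^1(X,Y)_e=\delta_{X,Y}\,\delta_{e,0}-\eu{X}{Y}_e .
\end{equation}
Here $\eu{X}{Y}_e$ is the Euler form on graded modules, evaluated on $X$ and a shift of $Y$ by $e$. It is bilinear in the graded dimension vectors, and $\sum_e\eu{\,}{\,}_e=\eu{\,}{\,}$.

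For primitive $\gamma$, the spaces $M^s_\theta(k\gamma)$ form a system of level $-\eu{\gamma}{\gamma}_0$. If this level is negative, then by (\ref{ext}) the system is empty or is the single point $C_{1,0}$. In particular it is standard.

\begin{lemma}\label{transfer}
Let $(\ma,\lambda,\eta)$ and $(\ma',\lambda',\eta')$ be as above. Let $S_1,\ldots,S_r$ be disjoint constructible sets of fixed stable objects of $\ma$, of graded dimension vectors $\gamma_1,\ldots,\gamma_r$. Let $S'_a$ and $\gamma'_a$ be similar data for $\ma'$. Assume that for all $a,b,e$
\[S_a\approx S'_a,\qquad\eu{\gamma_a}{\gamma_b}_e=\eu{\gamma'_a}{\gamma'_b}_e,\qquad\eta(\gamma_a)=\eta'(\gamma'_a).\]
Given $n_1,\ldots,n_r\geq0$, let $F$ be the set of $\eta$-stable objects whose limit exists and consists of exactly $n_a$ summands from each $S_a$, counted with multiplicity. Define $F'$ in the same way. Then $F$ and $F'$ are constructible and $F\approx F'$.
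\end{lemma}
\begin{proof}See Appendix A.\end{proof}

Our induction needs quivers with nilpotency conditions. For $w:Q_1\ra\mathbb{R}$, call a $\bc Q$-module \emph{$w$-null} if every oriented cycle $p$ of positive length with total weight $w(p)\leq0$ has trace zero on it. Equivalently, all such cycles act nilpotently. So a module is $w$-null if and only if its composition factors are. If $w>0$ there is no condition.

In total dimension at most $n$, the invariant functions are generated by the traces of the cycles of length at most $n^2$ \cite{LBP}. We call these cycles \emph{short}. By homogeneity, $w$-nullity can be tested on short cycles. Consider the following statements.
\begin{itemize}
\item[$(A_n)$] For all $Q,\theta,w$, all primitive $\beta$ with $\theta(\beta)=0$, and all $h$ with $h|\beta|\leq n$, the $w$-null $\theta$-stable $\bc Q$-modules of dimension vectors $\beta,2\beta,\ldots,h\beta$ form a standard system of level $-\eu{\beta}{\beta}$.
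\item[$(A'_n)$] The same holds whenever $\theta$ is nonzero at some vertex in the support of $\beta$.
\end{itemize}

Return to $(\ma,\lambda,\eta)$. Fix $h$ and a primitive $\beta$ with $\theta(\beta)=\eta(\beta)=0$. Let $\Gamma$ be a finite set of primitive normalized graded dimension vectors on which $\theta$ vanishes. A \emph{type} of degree $k$, where $1\leq k\leq h$, is a function $\mu:\Gamma\ra\bz_{\geq0}$ with $\sum\mu(\gamma)\bar\gamma=k\beta$. Put $|\mu|=\sum\mu(\gamma)$.

Let $\Sigma$ be a set of types which contains every type proportional to one of its members, and put $h_\gamma=\max_{\mu\in\Sigma}\mu(\gamma)$. For each $\gamma\in\Gamma$ let $S^\gamma$ be a system of length $h_\gamma$ and level $-\eu{\gamma}{\gamma}_0$, with $S^\gamma_k\subset M^s_\theta(k\gamma)$. An object \emph{has type $\mu$} if its limit is a sum of members of these systems, and the summands from $S^\gamma$ have total dimension vector $\mu(\gamma)\gamma$. Let $F_k$ be the set of $\eta$-stable objects which have a type of degree $k$ in $\Sigma$. This defines a system $F$ of level $-\eu{\beta}{\beta}$.

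\begin{prop}\label{key}
Suppose that every $S^\gamma$ is standard and that $|\mu|\leq n$ for all $\mu\in\Sigma$. Assume either
\begin{enumerate}
\item[(a)] $(A_n)$ holds, or
\item[(b)] $(A'_n)$ holds, and the support of each $\mu\in\Sigma$ contains some $\gamma$ with $\eta(\gamma)\neq0$.
\end{enumerate}
Then $F$ is standard.
\end{prop}
\begin{proof}
Choose $S^\gamma\sqcup T^\gamma\approx P^\gamma$ as in (\ref{std}). If $S^\gamma$ is empty or has negative level, take $T^\gamma=\emptyset$ and $P^\gamma=S^\gamma$. Let $S,T,P$ be the disjoint unions over $\gamma$, and let $T^{(1)},\ldots,T^{(n+1)}$ be copies of $T$.

\emph{The auxiliary quiver.} Let $Q'$ have one vertex for each cell of $P\sqcup T^{(1)}\sqcup\cdots\sqcup T^{(n+1)}$. For a cell $c=C_{j,i}$ belonging to $\gamma$, put $u_c=j\gamma$. Draw
\[\delta_{c,c'}\,\delta_{e,0}-\eu{u_c}{u_{c'}}_e\]
arrows of weight $\lambda'=e$ from $c$ to $c'$. This number is nonnegative. Indeed, if $e\neq0$ or the cells belong to different $\gamma$, apply (\ref{ext}) to members of the corresponding systems, which are nonempty. In the remaining case either $\eu{\gamma}{\gamma}_0\leq0$, or $\eu{\gamma}{\gamma}_0=1$ and $\gamma$ has only the cell $C_{1,0}$.

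The vertex $c=C_{j,i}$ has $1-j^2\eu{\gamma}{\gamma}_0\geq i$ loops of weight $0$. Choose $i$ of them and call them \emph{free}. If $c$ is small, some loop of weight $0$ at $c$ is not free. Put $\theta'=0$ and $\eta'(c)=\eta(u_c)$.

We identify the cell $c$ with the set of simple $Q'$-modules supported at $c$ on which all non-free arrows vanish. This identification preserves the gerbes, the forms $\eu{\,}{\,}_e$ and $\eta$. Using $S\sqcup T\approx P$, we write $P=S\sqcup T^{(0)}$ as sets of simple $Q'$-modules.

Consider the $\eta'$-stable $Q'$-modules with type in $\Sigma$. Let $F^{(l)}$ consist of those whose limit has all its summands in $S\sqcup T^{(1)}\sqcup\cdots\sqcup T^{(l)}$, and at least one summand in each of $T^{(1)},\ldots,T^{(l)}$. Define $G^{(l)}$ in the same way with $P$ in place of $S$. We split $G^{(l)}$ according to whether some summand lies in $T^{(0)}$. Lemma \ref{transfer} then gives
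\begin{equation}\label{tele}
F\approx F^{(0)},\qquad G^{(l)}\approx F^{(l)}\sqcup F^{(l+1)}\quad(0\leq l\leq n).
\end{equation}
Moreover $F^{(n+1)}=\emptyset$, since these limits have at most $n$ summands.

\emph{The systems $G^{(l)}$ are standard.} For small $\e>0$, put $w'(a)=\e^2$ if $a$ is free and $w'(a)=\lambda'(a)-\e$ otherwise. A short cycle $p$ has $w'(p)\leq0$ exactly when $\lambda'(p)\leq0$ and $p$ contains a non-free arrow.

Let $V$ have total dimension at most $n$. Its limit exists if and only if its short traces of negative $\lambda'$-weight vanish. In that case the limit has the same traces of weight $0$ as $V$, and its other traces vanish. The limit is a sum of members of the cells exactly when its short traces containing a non-free arrow vanish. Hence the limit of $V$ exists and is such a sum if and only if $V$ is $w'$-null.

The other conditions defining $G^{(l)}$ depend only on the dimension vector $v'$ of $V$, and they are invariant under rescaling within degrees at most $h$. If $v'$ has type $\mu$, then $|v'|\leq|\mu|\leq n$. A primitive $v'$ of degree $j$ has $\eu{v'}{v'}=j^2\eu{\beta}{\beta}$. Thus $G^{(l)}$ is a finite disjoint union of systems covered by $(A_n)$, or by $(A'_n)$ in case (b), placed as in Lemma \ref{formal}(3). So $G^{(l)}$ is standard.

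For $l\geq1$, the support of $v'$ carries a non-free loop of weight $0$. Its trace must vanish, so $G^{(l)}$ is small, and hence $F^{(l)}$ is small. By (\ref{tele}), Lemma \ref{formal}(2) and descending induction on $l$, every $F^{(l)}$ is standard.
\end{proof}

We now specialize to wall-crossing. Let $\lambda=0$, and let $\mb$ be either $\ma$ or its subcategory of $w$-null objects. Let $S^\gamma_k$ be the set of all stable objects in $\mb$ of dimension vector $k\gamma$. Let $\Gamma$ consist of the primitive $\gamma\leq h\beta$ with $S^\gamma_k\neq\emptyset$ for some $k$. Let $\Sigma$ consist of the types whose support contains some $\gamma$ with $\eta(\gamma)\neq0$. Such a support has at least two elements, because $\eta(\beta)=0$. Denote the resulting system by $F(\eta)$, and put
\[\kappa(u):=\eu{u}{\beta}-\eu{\beta}{u}.\]

\begin{lemma}\label{wall}
(1) The $\eta$-stable objects in $\mb$ of dimension vectors $\beta,\ldots,h\beta$ form the system $(S^\beta_k)_{k\leq h}\sqcup F(\eta)$.

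(2) $F(\eta)$ is small if $\eta=\kappa$, and also if $\kappa$ vanishes on all objects of $\ma$.
\end{lemma}
\begin{proof}
If $\eta$ vanishes on all stable factors of $V$, then $V$ is $\eta$-stable exactly when it is stable. This gives (1).

In both cases of (2), a member $V$ of $F(\eta)$ lies in an exact sequence $0\ra U\ra V\ra W\ra0$ in $\ma$, with $U,W\neq0$ and $\kappa(U)\leq0$. The last inequality says that $\eu{U}{W}\leq\eu{W}{U}$. Since $V$ has only scalar endomorphisms, $\Hom(W,U)=0$ and $\Ext^1(W,U)\neq0$. Hence $\eu{U}{W}\leq\eu{W}{U}<0$. The stack of such sequences has dimension
\[-\eu{U}{U}-\eu{W}{W}-\eu{W}{U}=-\eu{V}{V}+\eu{U}{W}<-\eu{V}{V}.\]
So the objects $V$ form a set of dimension less than $1-\eu{V}{V}$.
\end{proof}

\section{Moduli spaces of quiver representations.}
\begin{thm}\label{quiver}$(A_n)$ holds for every $n$.\end{thm}
\begin{proof}
The statement $(A_0)$ is empty. Assume $(A_{n-1})$, and let $Q,\theta,w,\beta,h$ be as in $(A_n)$. We replace $Q$ by the support of $\beta$. We may assume that it is connected, since otherwise there are no stable modules. Write $X(\theta)$ for the system in question.

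We shall use the following observation. If the support of a type $\mu$ contains some $\gamma$ with $|\gamma|\geq2$, then $|\mu|<n$. This applies to every type when $\theta\neq0$. Indeed, a vertex at which $\theta\neq0$ must occur in some $\gamma$ of the support, and $\theta(\gamma)=0$.

\medskip\noindent\emph{Case 1: $Q$ is acyclic with at least three vertices.}
Here $w$ plays no role. We may assume $\theta\neq0$, as $X(0)=\emptyset$. For every $\eta$ with $\eta(\beta)=0$, Lemma \ref{wall} gives
\begin{equation}\label{cross}X(\theta+\e\eta)=X(\theta)\sqcup F(\eta).\end{equation}
The systems $S^\gamma$ defining $F(\eta)$ have $h_\gamma|\gamma|<n$, so they are standard. Also $|\mu|<n$ for all types. Thus $F(\eta)$ is standard by Proposition \ref{key}(a).

Suppose first that the half-line $\theta_t=\theta+t\kappa$, $t\geq0$, avoids $0$. The function $\kappa$ is positive on the simple module at a sink, so $X(\theta_t)=\emptyset$ for $t\gg0$. The system changes at only finitely many $t$. If $X(\theta_{t+\e})$ is standard, then so is $X(\theta_t)$, by (\ref{cross}) with $\eta=\kappa$ and Lemmas \ref{wall}(2) and \ref{formal}(2). Then $X(\theta_{t-\e})$ is standard, by (\ref{cross}) with $\eta=-\kappa$. Descending to $t=0$ shows that $X(\theta)$ is standard.

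If the half-line contains $0$, then $\theta$ is a nonzero multiple of $\kappa$. Since there are at least three vertices, we can choose $\eta$ not proportional to $\kappa$. Then $X(\theta+\e\eta)$ is standard by the last paragraph, and $F(\eta)$ is small by Lemma \ref{wall}(2). Again $X(\theta)$ is standard.

\medskip
In the remaining cases we first adjust $w$. Subtracting a small constant, perturbing and scaling, we may assume that $w$ is integral and injective, and that no short cycle has weight $0$. This does not change the null modules of total dimension at most $n$.

\medskip\noindent\emph{Case 2: $\theta\neq0$.}
Take $\lambda=w$ and $\eta=0$. A semistable module is $w$-null if and only if it has a limit in the affine quotient $M_0(k\beta)$. Since $M_\theta(k\beta)\ra M_0(k\beta)$ is projective, this is equivalent to having a limit in $M_\theta(k\beta)$. So $X(\theta)$ is the system $F$ of Proposition \ref{key}, formed with all fixed stable modules and all types. Only finitely many $\gamma$ occur, since they are normalized, have connected support and satisfy $|\gamma|\leq n$.

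By the choice of $w$, the support of $\gamma$ in $Q_\lambda$ has neither oriented cycles nor parallel arrows. If it has at least three vertices, $S^\gamma$ is standard by Case 1. Otherwise it is of type $A_1$ or $A_2$, and $S^\gamma$ has negative level. Since $|\mu|<n$, Proposition \ref{key}(a) applies. This proves $(A'_n)$.

\medskip\noindent\emph{Case 3: $\theta=0$ and $Q$ has at least two vertices.}
If $\kappa\neq0$ put $\eta=\kappa$. Otherwise take any $\eta\neq0$ with $\eta(\beta)=0$. By Lemma \ref{wall}, $X(\eta)=X(0)\sqcup F(\eta)$ with $F(\eta)$ small. The system $X(\eta)$ is standard by Case 2. The systems $S^\gamma$ are standard by $(A_{n-1})$, so $F(\eta)$ is standard by Proposition \ref{key}(b). Hence $X(0)$ is standard.

\medskip\noindent\emph{Case 4: $Q$ has one vertex.}
For $s\geq1$, let $w_s$ be obtained from $w$ by multiplying the negative weights by $s$. Let $Y(s)$ be the system of $w_s$-null simple modules. We must show that $Y(1)$ is standard.

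For $s\gg0$, every short cycle containing a negative arrow has negative weight. A null module then has the same invariants as the module obtained from it by setting the negative arrows to zero. If it is simple, these arrows therefore vanish on it. So $Y(s)=C_{1,i}$ for $s\gg0$, where $i$ is the number of positive arrows.

The system $Y(s)$ changes at only finitely many rational $s>1$. Fix one of them. Take for $\lambda$ a positive integral multiple of $w_s$, and let $\eta=0$. A short cycle has $w_{s-\e}\leq0$ if and only if it has $\lambda<0$. Hence $Y(s-\e)$ consists of all simple modules which have a limit, while $Y(s)=Y(s+\e)$ consists of those whose limit has all arrows zero.

The quiver $Q_\lambda$ has no loops. Let $\gamma_0$ be the dimension vector of a single vertex, so that $S^{\gamma_0}$ is a point. We obtain $Y(s-\e)=Y(s)\sqcup F$, where $F$ is formed with all fixed simple modules and with the types whose support is not $\{\gamma_0\}$. These types have $|\mu|<n$. For $\gamma\neq\gamma_0$, the system $S^\gamma$ is standard by Case 3, applied with positive weights. So $F$ is standard by Proposition \ref{key}(a). Descending to $s=1$ finishes the proof.
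\end{proof}

\section{Stable sheaves on $\p^2$.}
In this section we prove the following theorem. Together with Lemma \ref{formal}(4) it gives Theorem \ref{I3}.
\begin{thm}\label{plane}
Let $\beta\in K(\p^2)$ be primitive, either of positive rank or of rank $0$ and positive degree. For every $h$, the system $(M^s(k\beta))_{k\leq h}$ is standard of level $-\eu{\beta}{\beta}$.
\end{thm}

Write the Chern character of a class $v$ as $(r,c,e)$, and put $\Delta(v)=c^2-2re$. By Riemann--Roch,
\[\eu{v}{v}=r^2-\Delta(v),\qquad\eu{u}{v}-\eu{v}{u}=3(r_uc_v-r_vc_u).\]
For $\sigma=(s,t)$ with $t>0$, we use the usual Bridgeland stability condition on $D^b(\p^2)$ \cite{ABCH}. Its central charge is
\[Z_\sigma=-\theta_\sigma+\sqrt{-1}\,t(c-sr),\qquad\theta_\sigma=e-sc+\tfrac12(s^2-t^2)r.\]
Let $\ma_\sigma$ be the abelian category of $\sigma$-semistable objects of phase $\frac12$. For $\beta=(r,c,e)$ put
\[\ell_\beta=\{\sigma\mid\theta_\sigma(\beta)=0,\ c-sr>0\}.\]
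If $\Delta(\beta)>0$ and $\ell_\beta\neq\emptyset$, then $\ell_\beta$ is a vertical line or a branch of a hyperbola, parametrized by $t\in(0,\infty)$. For $\sigma\in\ell_\beta$, let $X(\sigma)$ be the system of stable objects of $\ma_\sigma$ of classes $\beta,\ldots,h\beta$.

We need the following known facts.
\begin{itemize}
\item[(B1)] A suitably twisted and shifted Beilinson equivalence identifies $\ma_\sigma$ with the category of semistable modules over the Beilinson algebra for some King stability (\cite{ABCH,BMW} and \cite[\S\S1--2]{LZ}).
\item[(B2)] $\Ext^i(V,V')=0$ for $V,V'\in\ma_\sigma$ and $i\geq2$ (\cite[\S2]{LZ}; see also \cite{Bou}).
\item[(B3)] Semistable objects have $\Delta\geq0$, and line bundles are stable for every $\sigma$ \cite{ABCH,MSch}.
\item[(B4)] $X(\sigma)$ is locally constant on $\ell_\beta$ outside a locally finite set. For $\sigma'\in\ell_\beta$ close to $\sigma$, the members of $X(\sigma')$ are the $\theta_{\sigma'}$-stable objects of $\ma_\sigma$ of the given classes \cite{LZ,MSch}.
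\item[(B5)] If $\beta$ is as in Theorem \ref{plane} and $\Delta(\beta)>0$, then $X(\sigma)=(M^s(k\beta))_{k\leq h}$ for $\sigma\in\ell_\beta$ with $t\gg0$ \cite{BMW,Woo,Bou}.
\end{itemize}
By (B1) and (B2), Section 3 applies to $\ma_\sigma$ with $\lambda=0$.

\begin{lemma}\label{empty}
If $t<\frac12$, every object $V$ of $\ma_\sigma$ has $\Delta(V)=0$.
\end{lemma}
\begin{proof}
Let $a$ be the least integer greater than $s+t$, and let $b\in\{a,a+1\}$. Then $b-3<s-t$. So $\mo(b)$ has phase in $(\frac12,1)$, and $\mo(b-3)[1]$ has phase in $(0,\frac12)$. By (B3), $\Hom(\mo(b),V[j])=0$ for $j\leq0$. For $j\geq1$ this group is dual to $\Hom(V,\mo(b-3)[2-j])$, which also vanishes. Hence $\eu{\mo(a)}{V}=\eu{\mo(a+1)}{V}=0$, and the class of $V$ is a multiple of that of $\mo(a-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
If $\Delta(\beta)\leq0$, the level is negative and there is nothing to prove, either for sheaves or for $X(\sigma)$. By (B5) it is therefore enough to show that $X(\sigma)$ is standard for every primitive $\beta$ with $\Delta(\beta)>0$, every $h$ and every $\sigma\in\ell_\beta$. We use induction on the positive integer $\Delta(h\beta)$.

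Differentiating along $\ell_\beta$ gives
\[\frac{d}{dt}\theta_\sigma=-\frac{t}{3(c-sr)}\,\kappa .\]
Let $\sigma_-$ and $\sigma_+$ be points of $\ell_\beta$ just below and just above $\sigma$. By (B4) and Lemma \ref{wall},
\begin{equation}\label{pcross}
X(\sigma_-)=X(\sigma)\sqcup F(\kappa),\qquad X(\sigma_+)=X(\sigma)\sqcup F(-\kappa),
\end{equation}
and $F(\kappa)$ is small.

On the plane $\theta_\sigma=0$ we have
\[\Delta=\big(c-(s-t)r\big)\big(c-(s+t)r\big).\]
On a nonzero object of $\ma_\sigma$ the two factors have positive sum and, by (B3), nonnegative product. So both are nonnegative, and they are not both zero. A type $\mu$ occurring in $F(\pm\kappa)$ has at least two elements in its support. Hence each factor is at most as large on $\mu(\gamma)\gamma$ as on $h\beta$, and one of them is smaller. It follows that $\Delta(h_\gamma\gamma)<\Delta(h\beta)$.

By induction every $S^\gamma$ is standard. Proposition \ref{key} and Theorem \ref{quiver} then show that $F(\kappa)$ and $F(-\kappa)$ are standard. By (\ref{pcross}) and Lemma \ref{formal}, if $X(\sigma_-)$ is standard, so are $X(\sigma)$ and $X(\sigma_+)$. Finally $X(\sigma)=\emptyset$ for $t<\frac12$ by Lemma \ref{empty}, and any point of $\ell_\beta$ is reached from there in finitely many steps.
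\end{proof}

\begin{thm}\label{fine}
For $\beta$ as in Theorem \ref{plane}, $M^s(\beta)$ is piecewise isomorphic to the disjoint union of $b_{2i}(M^s(\beta))$ copies of $\ba^i$ for $i\geq0$.
\end{thm}
\begin{proof}
If $M^s(\beta)$ is nonempty, it is smooth, projective and irreducible of dimension $1-\eu{\beta}{\beta}$ \cite{DL,LP}. Theorem \ref{plane} with $h=1$ shows that $E(M^s(\beta))$ is a polynomial in $q$, so it equals $\sum b_{2i}q^i$. Now apply Proposition \ref{compare}.
\end{proof}
This gives Theorem \ref{I2}, since the Betti numbers of $M(d,\chi)$ are the same for all $\chi$ coprime to $d$ \cite{Bou,MS}.

\section{$M(d,\chi)$ and $M(d,\chi')$.}
\begin{thm}\label{class}
If $\gcd(d,\chi)=\gcd(d,\chi')$, then $M^s(d,\chi)\sim M^s(d,\chi')$ and $M(d,\chi)\sim M(d,\chi')$. If $d\geq3$ and $\gcd(d,\chi)\neq\gcd(d,\chi')$, then $E(M(d,\chi))\neq E(M(d,\chi'))$.
\end{thm}

Write $(d,\chi)=h(d_0,\chi_0)$ with $h=\gcd(d,\chi)$, and put $m=d_0^2$. The space $S_k:=M^s(kd_0,k\chi_0)$ is irreducible of dimension $mk^2+1$ \cite{LP}. The system $(S_k)_{k\leq h}$ is standard of level $m$ by Theorem \ref{plane}. We use three sequences of invariants:
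\begin{itemize}
\item $s_k=E(S_k)$;
\item $a_k$ is the Hodge--Deligne series of the stack of semistable sheaves with invariants $(kd_0,k\chi_0)$, and $a_0=1$;
\item $\omega_k$ is the Hodge polynomial of the intersection cohomology of $M(kd_0,k\chi_0)$.
\end{itemize}
By \cite{Bou,MS}, $\omega_k$ is a polynomial in $q$ which depends only on the product $kd_0$. It is monic of degree $mk^2+1$.

Put $\Exp f(q^{1/2},x)=\exp\sum_{r\geq1}\frac1rf(q^{r/2},x^r)$. Semistable sheaves of a fixed slope have vanishing $\Ext^2$ and a symmetric Euler form. So Meinhardt's theorem \cite[Theorem 1.1]{Mei}, which identifies Donaldson--Thomas invariants with intersection cohomology, gives
\begin{equation}\label{DT}
\sum_{k\geq0}(-1)^{mk}q^{-mk^2/2}a_kx^k=\Exp\Big(\sum_{k\geq1}(-1)^{mk}q^{-mk^2/2}\frac{\omega_k}{q-1}x^k\Big).
\end{equation}
We also need the analogue for sheaves of a formula of Mozgovoy and Reineke \cite{MR}.

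\begin{lemma}\label{count}
Each $s_k$ is a polynomial in $q$. Define $g_k$ by
\[\sum_{k\geq0}g_kx^k=\Exp\Big(\sum_{k\geq1}\frac{s_k}{1-q}x^k\Big).\]
Then for every $k\geq1$
\begin{equation}\label{MR}\sum_{j=0}^kq^{mj(k-j)}a_{k-j}\,g_j=0.\end{equation}
\end{lemma}
\begin{proof}See Appendix B.\end{proof}

\begin{flushleft}{\textbf{$\lozenge$ Equal greatest common divisors}}\end{flushleft}
\begin{proof}[Proof of the first part of Theorem \ref{class}]
By (\ref{DT}) the $a_k$ do not depend on $\chi_0$. By (\ref{MR}) neither do the $g_k$, and hence neither do the $s_k$. Let $S'_k$ be the spaces attached to $\chi'$. Proposition \ref{compare} gives $S_k\sim S'_k$ for every $k\leq h$.

Taking direct sums defines a bijective morphism
\begin{equation}\label{luna}\coprod_{\sum kn_k=h}\ \prod_k\Sym^{n_k}S_k\longrightarrow M(d,\chi).\end{equation}
Symmetric powers and products preserve $\sim$. Hence $M(d,\chi)\sim M(d,\chi')$.
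\end{proof}

\begin{flushleft}{\textbf{$\lozenge$ Different greatest common divisors}}\end{flushleft}
Put $D=\omega_h-E(M(d,\chi))$ and $\delta=m(h-1)=d^2(h-1)/h^2$. Clearly $D=0$ if $h=1$.

\begin{lemma}\label{defect}
If $h\geq3$, then $\deg D=d^2+1-\delta$. If $h=2$, then
\begin{equation}\label{htwo}
D=\sum_{i=1}^{m-1}q^i\,\frac{s_1(q)^2+(-1)^is_1(q^2)}2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $h\geq3$, and expand in descending powers of $q$. For $k\geq1$ the leading term of $g_k$ is $-q^{mk^2}$, so by (\ref{MR}) that of $a_k$ is $q^{mk^2}$. Also $g_h+s_h/(q-1)$ has degree at most $d^2-2\delta$. For $k=h$, the $j$-th term of (\ref{MR}) has degree $d^2-mj(h-j)$. Among $0<j<h$ this is largest exactly for $j=1$ and $j=h-1$. Therefore
\[a_h=\frac{s_h}{q-1}+2q^{d^2-\delta}+\text{lower terms}.\]
In (\ref{DT}), a partition $(k_i)$ of $h$ contributes to $a_h$ in degrees at most $d^2-m\sum_{i<j}k_ik_j$. Among partitions with several parts this is largest exactly for $(h-1,1)$. Therefore
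\[a_h=\frac{\omega_h}{q-1}+q^{d^2-\delta}+\text{lower terms}.\]
So $\omega_h-s_h$ has degree $d^2+1-\delta$. By (\ref{luna}) the strictly semistable locus has dimension $d^2+2-2\delta$, which is smaller because $\delta\geq2$. This proves the first statement.

For $h=2$, put $y=s_1(q)^2/(q-1)^2$ and $z=s_1(q^2)/(q^2-1)$. Equations (\ref{MR}) and (\ref{DT}) give
\[a_2=\frac{s_2}{q-1}+q^my-\frac{y-z}2=\frac{\omega_2}{q-1}+q^m\,\frac{y+(-1)^mz}2 .\]
Hence $\omega_2-s_2$ is the sum in (\ref{htwo}) extended to $0\leq i\leq m-1$. The term with $i=0$ is $E(\Sym^2S_1)$, so (\ref{htwo}) follows from (\ref{luna}).
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{class}]
Fix $d\geq3$. Since $\omega_h$ depends only on $d$, it suffices to show that $D$ determines $h$.

If $h=2$, then $m\geq4$ and $s_1(1)\geq2$, so (\ref{htwo}) gives $D(1)>0$. It also gives $\deg D\leq3m+1=d^2+1-\delta$. Thus $D=0$ exactly when $h=1$. The number $\delta$ is strictly decreasing in $h\geq2$. By Lemma \ref{defect}, the degree of $D$ is therefore strictly increasing along the divisors $h\geq2$ of $d$.
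\end{proof}

The hypothesis $d\geq3$ is needed, since $M(2,0)\simeq M(2,1)\simeq\p^5$.

\begin{cor}\label{two}
Let $\gcd(d,\chi)=2$, and write $[M(d/2,1)]=p(\bl)$. Then in $K_0(\mathrm{Var}_{\bc})$
\[[M(d,\chi)]=[M(d,1)]-\sum_{i=1}^{d^2/4-1}\bl^i\,\frac{p(\bl)^2+(-1)^ip(\bl^2)}2 ,\]
where each fraction is a polynomial in $\bl$ with integer coefficients.
\end{cor}
\begin{proof}
By (\ref{htwo}) it is enough to show that $[M(d,\chi)]\in\bz[\bl]$. We have $[\Sym^2S_1]\in\bz[\bl]$, by Theorem \ref{fine} and the identity $[\Sym^2\ba^i]=\bl^{2i}$. By Theorem \ref{plane} it remains to show that $[N_{2,i}]\in\bz[\bl]$.

The traces split off a factor $\ba^i$. What remains is a tuple of $i$ vectors in $\mathfrak{sl}_2$ up to $SO_3$, whose Gram matrix has rank $2$ or $3$. Each of these two strata is a Zariski locally trivial fibration over the Grassmannian of kernels. In rank $2$ the fiber is the space of nondegenerate symmetric $2\times2$ matrices. In rank $3$ it is the space of pairs $(B,b)$, with $B$ symmetric of size $3$ and $b^2=\det B\neq0$. The map $(B,b)\mapsto B/b$ identifies this with the space of nondegenerate symmetric $3\times3$ matrices. Both fibers have class in $\bz[\bl]$, as one sees inductively by stratifying all symmetric matrices by their kernels.
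\end{proof}

For example, with the value of $[M(4,1)]$ from \cite{Y1}, the coefficients of $1,\bl,\ldots,\bl^{17}$ in $[M(4,2)]$ are
\[1,\ 2,\ 4,\ 8,\ 9,\ 10,\ 8,\ 9,\ 8,\ 11,\ 11,\ 14,\ 13,\ 14,\ 10,\ 6,\ 2,\ 1.\]
So $M(4,2)$ has Euler number $141$, whereas $M(4,1)$ has Euler number $192$.

\section*{Appendix}
\appendix
\section{Proof of Lemma \ref{transfer}.}
The proof is a form of Luna's slice argument which keeps track of the $\gm$-action and of the field of definition; compare \cite{AHR}.

Let $v=\sum n_a\bar\gamma_a$. Let $R$ be the scheme of $\Lambda$-modules of dimension vector $v$, with its base change group $G$, and put $H=G\times\gm$. The semistable locus of $R$ is smooth because $\Ext^2$ vanishes. The normal space to the orbit of a semistable module $X$ is $\Ext^1(X,X)$.

The set $\prod_a\Sym^{n_a}S_a$ maps injectively to $M_\theta(v)$, and is piecewise isomorphic to $\prod_a\Sym^{n_a}S'_a$. Cover $M_\theta(v)$ by $\gm$-stable affine open sets. In such a chart, $V$ has limit a given fixed point $x$ exactly when the functions of weight $\leq0$ take the same values at $V$ and at $x$. So $F$ and the graph of the limit map are constructible. It therefore suffices to compare the fibers of $F$ and $F'$, with their gerbes, over corresponding scheme points $x$ and $x'$. Let $K$ be their common residue field, and extend scalars to $K$.

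\medskip\noindent\emph{Step 1: linearization.}
Choose a $\gm$-homogeneous semi-invariant which does not vanish at $x$. Let $\Spec B\subset R$ be its nonvanishing locus. Let $O\subset\Spec B$ be the closed $G$-orbit over $x$, with ideal $J$. It is smooth, $H$-stable and defined over $K$, although it need not have a $K$-point.

Let $A$ be the quotient of $B$ by the ideal generated by the homogeneous elements of $J^G$ of weight $\leq0$. The points of $\Spec A$ are the semistable modules with limit $x$, and $A^H=K$. This has two consequences. First, every $H$-isotypic component $A_\rho$ is finite dimensional. Second, every nonempty closed $H$-stable subset of $\Spec A$ meets $O$. By Krull's theorem the support of $\bigcap_lJ^lA$ misses $O$, so this intersection is zero. Hence
\begin{equation}\label{finitevec}A=\bigoplus_\rho\varprojlim_l\,(A/J^lA)_\rho .\end{equation}
Since taking invariants is exact, $A/J^lA$ is determined by the $H$-algebra $B/J^l$ and its ideal $J/J^l$. So by (\ref{finitevec}), $A$ depends only on the $H$-equivariant formal neighbourhood of $O$.

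Since $O$ is smooth and affine and $H$ is linearly reductive, the maps $B/J^l\ra B/J$ have compatible equivariant algebra sections. Likewise the maps $J/J^l\ra J/J^2$ have compatible equivariant $B/J$-linear sections. Together they identify the formal neighbourhood of $O$ with that of the zero section in its normal bundle. Thus $A$ is unchanged when $\Spec B$ is replaced by the normal bundle.

Let $\mg=[O/G]$, and let $\mn$ be the vector bundle on $\mg$ given by the normal bundle. Over $\overline K$ the point $x$ is a module $X=\bigoplus X_p\otimes W_p$, with distinct stable $X_p$. We have $\Aut X=\prod\GL(W_p)$, and the fiber of $\mn$ is
\begin{equation}\label{normal}\bigoplus_{p,p'}\Ext^1(X_p,X_{p'})\otimes\Hom(W_p,W_{p'}).\end{equation}
The normalized gradings of the $X_p$ are unique, so they define a grading of $\mn$ over $K$. On $G$-invariant functions this grading induces the given action of $\gm$. We conclude that $[\Spec A/G]$ is the closed substack of $\mn$ cut out by the homogeneous functions of weight $\leq0$ which vanish on the zero section.

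\medskip\noindent\emph{Step 2: comparison of the two linear models.}
The distinct summands $X_p$ form a finite \'etale $K$-scheme $I$, with a map to $\coprod S_a$ and a multiplicity function. Pull the $\gm$-gerbe back to $I$. Consider the stack of vector bundles on $I$ twisted by the inverse gerbe, with ranks equal to the multiplicities. Tensoring with the twisted universal module and pushing forward along $I\ra\Spec K$ gives a morphism from this $K$-stack to $\mg$. It is an isomorphism, because it is one over $\overline K$.

Since $S_a\approx S'_a$, we obtain an isomorphism $\mg\simeq\mg'$. It preserves the scalars, and over $\overline K$ it matches the factors $\GL(W_p)$.

By (\ref{ext}) and (\ref{normal}), the graded bundles $\mn$ and $\mn'$ become isomorphic over $\overline K$. The isomorphisms thus form a nonempty open subscheme of the affine space over $K$ of graded homomorphisms $\mn\ra\mn'$. As $K$ is infinite, it has a $K$-point. Step 1 now gives an isomorphism
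\begin{equation}\label{stackiso}[\Spec A/G]\simeq[\Spec A'/G']\end{equation}
over $K$ which preserves the scalars.

\medskip\noindent\emph{Step 3: stability.}
Scale $\eta$ and $\eta'$ by a common factor to make them integral. Let $L_\eta$ be the line bundle given by the character $\prod\det^{\eta_i}$ of $G$. Weighted filtrations of $V$ in $\ma$ correspond to maps $[\ba^1/\gm]\ra[\Spec A/G]$ sending $1$ to $V$, because $\Spec A$ is a union of fibers over $M_\theta(v)$. By King's criterion \cite{King}, $V$ is $\eta$-stable if and only if $L_\eta$ has weight zero for the scalars, and has negative weight at $0$ for every such map whose cocharacter at $0$ is not scalar.

On $\mn$, the bundle $L_\eta$ is pulled back from $\mg$, where it corresponds to the character $\prod_p\det(W_p)^{\eta(X_p)}$. So over $\overline K$ the isomorphism (\ref{stackiso}) carries $L_\eta$ to $L_{\eta'}$. Hence it identifies the stable loci. These are the fibers of $F$ and $F'$ with their $\gm$-gerbes, which proves the lemma.\qed

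\section{Proof of Lemma \ref{count}.}
We follow the argument of \cite{Rei,MR}. Fix $k$. Spread out the moduli spaces and stacks of degrees $\leq k$, and the piecewise isomorphisms of Theorem \ref{plane}, over a finitely generated subring of $\bc$. Below, $\mathbb{F}_q$ is any finite field over this ring.

The number of $\mathbb{F}_q$-points of $N_{j,i}$ is a polynomial in $q$ \cite{Rei}. By Theorem \ref{plane} the same is true of $S_j$ for $j\leq k$. Katz's theorem \cite{Katz} says that the counting polynomial of such a variety is its Hodge--Deligne polynomial. So $s_j\in\bz[q]$ and $\#S_j(\mathbb{F}_q)=s_j(q)$.

Over $\mathbb{F}_q$, the semistable sheaves of slope $\chi_0/d_0$ form an abelian category of finite length, and $\Ext^2=0$ on it by Serre duality. A sheaf with invariants $j(d_0,\chi_0)$ is said to have degree $j$. The Euler form of sheaves of degrees $j$ and $j'$ is $-mjj'$. The simple objects correspond to the closed points of the $S_j$. A point of $S_j$ with residue field $\mathbb{F}_{q^l}$ gives a simple object $X$ of degree $jl$, whose endomorphism field has $q_X=q^l$ elements.

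M\"obius inversion in the lattice of subobjects shows that, in the Hall algebra, the inverse of the sum of all objects is
\[\sum_{V=\bigoplus X^{n_X}}\ \prod_X(-1)^{n_X}q_X^{n_X(n_X-1)/2}\ [V],\]
where $V$ runs over the semisimple objects. Since $\Ext^2=0$, the map $[V]\mapsto x^{\deg V}/\#\Aut V$ is multiplicative for the product $x^j\circ x^{j'}=q^{mjj'}x^{j+j'}$. It sends the displayed element to the following series, in which the product is the ordinary one:
\[\prod_X\sum_{n\geq0}\frac{x^{n\deg X}}{(1-q_X)\cdots(1-q_X^n)}=\exp\sum_X\sum_{r\geq1}\frac{x^{r\deg X}}{r(1-q_X^r)}=\exp\sum_{j,r\geq1}\frac{\#S_j(\mathbb{F}_{q^r})\,x^{jr}}{r(1-q^r)}.\]
Up to degree $k$ this is $\sum g_jx^j$. Hence (\ref{MR}) holds with each $a_j$ replaced by the weighted count $\sum_{\deg V=j}1/\#\Aut V$.

In particular these counts are rational functions of $q$. The stack of degree $j$ is the quotient of an open subset of a Quot scheme by a general linear group. The number of points of this open subset is a rational function of $q$ with integer values, hence is a polynomial. By Katz's theorem again, the weighted count equals $a_j$.\qed

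\end{document}
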